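\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\nP}{\mathbb{P}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Double adjoint embeddings of surfaces]{Syzygies and secant varieties of double adjoint embeddings of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mukai's conjecture on the syzygies of adjoint line bundles on surfaces was recently shown to be false. We prove that its double adjoint form is true. If $A$ is an ample and $P$ is a nef line bundle on an arbitrary nonsingular projective surface $X$, then $2K_X+(p+6)A+P$ satisfies the property $N_p$ for every $p\geq 1$. Neither the coefficient of $p$ nor the constant $6$ can be lowered. We also show that the variety of secant lines of the embedding by $2K_X+9A+P$ has normal Du Bois singularities. The proof cuts the surface by a reducible hyperplane section. Its main technical ingredient is a vanishing theorem on symmetric products of curves that applies to incomplete linear series.
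\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent All varieties in this paper are defined over an algebraically closed field $\Bbbk$ of characteristic zero, and line bundles on curves and surfaces are written additively. Let
$$
X\subseteq \nP(H^0(X,L))=\nP^r
$$
be a nonsingular projective variety embedded by a very ample line bundle $L$. Recall that $L$ satisfies the \emph{property $N_0$} if $X$ is projectively normal. For $p\geq 1$, it satisfies the \emph{property $N_p$} if moreover the ideal of $X$ is generated by quadrics whose syzygies are linear for $p-1$ steps. On a curve, Green's theorem \cite{G1} says that $K_X+(p+3)A$ satisfies $N_p$ for every ample line bundle $A$.

In view of Reider's theorem \cite{Re}, Mukai conjectured that on a surface the line bundle
$$
K_X+(p+4)A+P
$$
satisfies $N_p$ whenever $A$ is ample and $P$ is nef (see \cite[\S4]{EL93} and \cite{CP}). Progress has been of two kinds. One line of work restricts the surface, as in the results of Butler \cite{Bu}, Gallego--Purnaprajna \cite{GP}, and Agostini--K\"uronya--Lozovanu \cite{AKL}. The other restricts the polarization. Ein--Lazarsfeld \cite{EL93} treated very ample $A$, and Bangere--Lacini \cite{BL} treated ample and base point free $A$ with $P=0$, both in all dimensions. Applied to $K_X+3A$ on a surface other than $\nP^2$, the latter theorem gives $N_p$ for $(p+4)K_X+(3p+9)A$ with $A$ merely ample. Thus each further syzygy costs a further copy of the canonical bundle. Very recently, Caucci--Park \cite{CP} disproved Mukai's conjecture by constructing a surface on which $K_X+5A$ fails $N_0$, and they asked for a reformulation that is both true and sharp.

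The same difficulty appears in the study of secant varieties. Ein--Niu--Park \cite{ENP} described the singularities and syzygies of the secant varieties of curves of large degree. In \cite[\S6]{ENP} they proposed to do the same for surfaces embedded by adjoint bundles of ample line bundles, and they pointed out that even the projective normality of such embeddings is unknown. Results for sufficiently positive embeddings, some of them effective, can be found in \cite{Ul, CS, CLPS, ChP, La}.

In this paper we show that one additional copy of the canonical bundle is enough for all $p$ at once. The first main result is the following.

\begin{theorem}\label{main1}
Let $X$ be a nonsingular projective surface, $A$ be an ample line bundle, and $P$ be a nef line bundle on $X$. For an integer $p\geq 1$, suppose that
$$
d\geq p+6.
$$
Then $2K_X+dA+P$ satisfies the property $N_p$. In particular, $2K_X+7A+P$ embeds $X$ as a projectively normal surface whose ideal is generated by quadrics.
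\end{theorem}

\noindent No assumption is made on the Kodaira dimension or the irregularity of $X$, and $A$ need not have any sections. In particular, Mukai's line bundle satisfies $N_p$ for every $p \geq 0$ once the base point free bundle $K_X+3A$ is added to it. The theorem also shows that on a given polarized surface the bound $p+4$ can be wrong only by a constant independent of $p$.

\begin{corollary}\label{cor}
Let $X$, $A$, $P$ and $p\geq 1$ be as above. Then one has the following:
\begin{enumerate}
\item If $tA-K_X$ is nef for an integer $t$, then $K_X+dA+P$ satisfies $N_p$ for $d\geq p+6+t$.
\item If $K_X$ is ample, then $mK_X$ satisfies $N_p$ for $m\geq p+8$.
\end{enumerate}
\end{corollary}

The second main result concerns the secant variety $\Sigma_1(X,L)\subseteq \nP^r$, the closure of the union of the secant lines to $X$.

\begin{theorem}\label{main2}
Let $X$, $A$ and $P$ be as in Theorem \ref{main1}, and let $L=2K_X+dA+P$ with
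$$
d\geq 9.
$$
Then $\Sigma_1(X,L)$ has normal Du Bois singularities.
\end{theorem}

\noindent For comparison, the theorems of Ullery \cite{Ul} and Chou--Song \cite{CS}, applied to the very ample bundle $K_X+4A$, give this conclusion for $7K_X+24A+P$.

Two examples show that the bound in Theorem \ref{main1} is optimal. (i) On $\nP^2$ with $A=\sO_{\nP^2}(1)$, the bundle $2K_X+6A$ is trivial. So the theorem fails for $p=1$ if $p+6$ is replaced by $p+5$. (ii) Let $X$ be a product of two elliptic curves, and $A$ be the product principal polarization. A line bundle satisfying $N_p$ separates $p+2$ points \cite[Theorem 1.1]{EGHP}. Restricting to a factor, we see that $2K_X+dA=dA$ can satisfy $N_p$ only if $d\geq p+3$. So the coefficient of $p$ cannot be lowered.

We do not decide whether the second copy of $K_X$ is necessary. The existence of a uniform bound for $K_X+dA$ on surfaces remains open, as does the extension of Theorem \ref{main2} to higher secant varieties.

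To prove Theorem \ref{main1}, we write the line bundle as a sum $L=B+G$ of two adjoint bundles, where $B$ separates $p+1$ points and $G=K_X+3A$. Choose nonsingular curves $C\in|B|$ and $D\in |G|$. Their union is a hyperplane section, defined by a linear form $\ell$. The section ring $R$ of $L$ has the same syzygies as $R/\ell R$, and there is an exact sequence
$$
0\longrightarrow \Gamma(-1)\longrightarrow R/\ell R\longrightarrow R(D,L|_D)\longrightarrow 0,
$$
where
$$
\Gamma=U\oplus\bigoplus_{m\geq 1}H^0(C,B+mL)
$$
and $U$ is the image of $H^0(X,B)$ in $H^0(C,B)$. The restriction $L|_D$ is an adjoint bundle on $D$, so Green's theorem takes care of the right-hand term. Because of the shift in degree, the left-hand term requires the vanishing of the \emph{weight-one} syzygies of $\Gamma$.

Weight-one syzygies on curves are the subject of the gonality theorem of Ein--Lazarsfeld \cite{EL15}, which was made effective by Rathmann \cite{Ra} and Niu--Park \cite{NP}. Rathmann's theorem needs $G|_C$ to be nonspecial, which is usually false here. Niu--Park need only an inequality between $h^1(C,G)$ and $h^0(C,B)$, and we observe that it follows from Riemann--Roch on the surface. When $X$ is irregular, however, the series $U$ is incomplete. We therefore extend their theorem to incomplete series. This is done by a codimension count on a Cartesian product of the curve.

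The paper is arranged as follows. Section \ref{sec:prelim} collects the facts we need on syzygies and adjoint bundles. Section \ref{sec:van} proves the vanishing theorem for curves. Section \ref{sec:main} contains the proofs of the main results, and Section \ref{sec:problems} lists some open problems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Syzygies}
Let $V$ be a finite dimensional vector space, and $\Gamma$ be a graded module over $\Sym V$. The \emph{Koszul cohomology group} $K_{i,q}(\Gamma;V)$ is the homology of the complex
$$
\wedge^{i+1}V\otimes \Gamma_{q-1}\longrightarrow \wedge^{i}V\otimes \Gamma_{q}\longrightarrow \wedge^{i-1}V\otimes \Gamma_{q+1}.
$$
For a line bundle $L$ on a projective variety $Y$, we put
$$
R(Y,L):=\bigoplus_{m\geq 0}H^0(Y,mL)\quad\text{and}\quad K_{i,q}(Y,L):=K_{i,q}\big(R(Y,L);H^0(Y,L)\big).
$$
Then $L$ satisfies $N_p$ if and only if it is very ample and
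\begin{equation}\label{eq:Np}
K_{i,q}(Y,L)=0\quad\text{for $0\leq i\leq p$ and $q\geq 2$}.
\end{equation}
The case $i=0$ of (\ref{eq:Np}) says that $R(Y,L)$ is generated in degree one. Hence an ample line bundle satisfying (\ref{eq:Np}) is automatically very ample.

\begin{lemma}\label{lem:koszul}
Let $\Gamma$ be a finitely generated graded $\Sym V$-module.
\begin{enumerate}
\item If $0\neq\ell\in V$ is a nonzerodivisor on $\Gamma$, then $K_{i,q}(\Gamma;V)\cong K_{i,q}(\Gamma/\ell\Gamma;V/\Bbbk\ell)$.
\item If a subspace $V_0\subseteq V$ annihilates $\Gamma$, then
$$
K_{i,q}(\Gamma;V)\cong\bigoplus_{a=0}^{i}\wedge^aV_0\otimes K_{i-a,q}(\Gamma;V/V_0).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), the minimal free resolution of $\Gamma$ stays exact and minimal modulo $\ell$. For (2), a complement of $V_0$ in $V$ splits the Koszul complex as the tensor product of $\wedge^\bullet V_0$, with zero differential, and the Koszul complex over $V/V_0$.
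\end{proof}

\begin{theorem}[Green {\cite[Theorem 4.a.1]{G1}, \cite[Theorem 2.2]{G2}}]\label{green}
On a nonsingular projective curve of genus $g$, every line bundle of degree at least $2g+1+p$ satisfies $N_p$. For $e\geq 1$, the line bundle $\sO_{\nP^2}(e)$ satisfies $N_e$.
\end{theorem}

\subsection{Adjoint line bundles}
Let $B$ be a line bundle on a curve or a surface $Y$. A subspace $U\subseteq H^0(Y,B)$ \emph{separates $n$ points} if $U\to H^0(\xi,B|_\xi)$ is surjective for every subscheme $\xi\subseteq Y$ of length $n$. It then separates any smaller number of points. When $U=H^0(Y,B)$, we say that $B$ separates $n$ points.

\begin{theorem}[Reider \cite{Re}, Beltrametti--Sommese \cite{BS}]\label{BS}
Let $N$ be a nef line bundle on a nonsingular projective surface $X$ with $N^2\geq 4n+1$, where $n\geq 1$. If $K_X+N$ does not separate $n$ points, then there is a nonzero effective divisor $D$ such that
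$$
N\cdot D-n\leq D^2<\tfrac12\, N\cdot D<n.
$$
\end{theorem}

We use it through the following well-known consequence.

\begin{lemma}\label{lem:adjoint}
Let $A$ be an ample and $P$ be a nef line bundle on a nonsingular projective surface $X$.
\begin{enumerate}
\item $K_X+(n+2)A+P$ separates $n$ points for every $n\geq 1$.
\item $K_X+3A$ is base point free, and it is ample unless $(X,A)=(\nP^2,\sO_{\nP^2}(1))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $N=(n+2)A+P$, so that $N^2\geq (n+2)^2\geq 4n+1$. A divisor $D$ as in Theorem \ref{BS} has $(n+2)A\cdot D<2n$, so $A\cdot D=1$. It also has $D^2\geq N\cdot D-n\geq 2$. This contradicts the Hodge index inequality $A^2D^2\leq (A\cdot D)^2$.

(2) The first assertion is the case $n=1$ of (1). If $K_X+3A$ is not ample, then by the cone theorem it vanishes on a $K_X$-negative extremal ray. Every curve $\gamma$ in this ray has $-K_X\cdot\gamma=3A\cdot\gamma\geq 3$. The classification of extremal rays on surfaces gives $X=\nP^2$, and then $A=\sO_{\nP^2}(1)$.
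\end{proof}

For an ample line bundle $F$, Kodaira vanishing and Riemann--Roch give $h^0(K_X+F)=\chi(\sO_X)+\frac12F\cdot(K_X+F)$. Thus, for an integer $a\geq 0$,
\begin{equation}\label{eq:RR}
h^0(K_X+F+aA)-h^0(K_X+F)=\tfrac a2\,A\cdot(K_X+aA)+a\,A\cdot F.
\end{equation}

\section{A vanishing theorem on symmetric products of curves}\label{sec:van}

\noindent In this section, $C$ is a nonsingular projective curve of genus $g$. We write $C_n$ for its $n$-th symmetric product and $C^b$ for its $b$-th Cartesian product, with $C^0$ a point.

\subsection{Secant sheaves}
Fix $n\geq 1$, and let $\mathscr{D}\subseteq C_n\times C$ be the universal divisor. For a line bundle $B$ on $C$, the \emph{secant sheaf}
$$
E_B:=\pr_{1,*}\big(\pr_2^*B|_{\mathscr D}\big)
$$
is a vector bundle of rank $n$ on $C_n$ with fiber $H^0(\xi,B|_\xi)$ over $\xi$. Put $N_B:=\det E_B$, and let $T(B)$ be the line bundle on $C_n$ to which $B^{\boxtimes n}$ descends. We have
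$$
N_{B+B'}=N_B\otimes T(B')\quad\text{and}\quad \omega_{C_n}=N_{K_C},
$$
and $T(\sO_C(x))$ is the line bundle of the divisor $x+C_{n-1}$ (see \cite[\S3.1]{ENP}). The bundle $N_B$ is the anti-invariant part of the direct image of $B^{\boxtimes n}$ under $C^n\to C_n$. So the K\"unneth formula gives
\begin{equation}\label{eq:cohN}
H^j(C_n,N_B)\cong\wedge^{n-j}H^0(C,B)\otimes S^jH^1(C,B).
\end{equation}
If $U\subseteq H^0(C,B)$ separates $n$ points, then evaluation gives an exact sequence of vector bundles
\begin{equation}\label{eq:MU}
0\longrightarrow M_U\longrightarrow U\otimes\sO_{C_n}\longrightarrow E_B\longrightarrow 0.
\end{equation}
We write $M_B$ for $M_U$ when $U=H^0(C,B)$.

\subsection{The vanishing theorem}
We begin with a dimension count.

\begin{lemma}\label{lem:dim}
Let $F$ be a line bundle on $C$, and let $b\geq 0$ and $i\geq 1$ be integers. Every irreducible component of the closed set
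$$
W_i:=\{(x_1,\ldots,x_b)\in C^b\mid h^0(F-x_1-\cdots-x_b)\geq i\}
$$
has dimension at most $h^0(F)-i$.
\end{lemma}

\begin{proof}
For $x\in W_i$, let $I(x)$ be the set of indices $s$ with
$$
h^0(F-x_1-\cdots-x_s)<h^0(F-x_1-\cdots-x_{s-1}).
$$
It has at most $h^0(F)-i$ elements. If $s\notin I(x)$, then $x_s$ is a base point of the nonempty linear system $|F-x_1-\cdots-x_{s-1}|$. So there are only finitely many choices for $x_s$ once $x_1,\ldots,x_{s-1}$ are given. Hence, for each $I$, the constructible set $\{x\in W_i\mid I(x)=I\}$ projects to $C^{I}$ with finite fibers. The lemma follows.
\end{proof}

The following is the main result of this section. For $n=1$, it is a form of Green's vanishing theorem \cite[Theorem 3.a.1]{G1}.

\begin{theorem}\label{vanishing}
Let $B$ and $F$ be line bundles on $C$, and let $U\subseteq H^0(C,B)$ be a subspace that separates $n$ points. For every integer $b\geq 0$, one has
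$$
H^q\big(C_n,M_U^{\otimes b}\otimes N_F\big)=0\quad\text{for }q<\min\{n,\ n+b-h^0(F)\}.
$$
\end{theorem}

\begin{proof}
Put $q(b):=\min\{n,\,n+b-h^0(F)\}$, and note that
\begin{equation}\label{eq:qb}
q(b-i)\geq q(b)-i\quad\text{for }0\leq i\leq b.
\end{equation}
Let $\pi$ and $\rho$ be the projections of $C_n\times C^b$ to $C_n$ and $C^b$. For $1\leq s\leq b$, let $\mathscr D_s$ be the pullback of $\mathscr D$ using the $s$-th coordinate of $C^b$. Consider the line bundle
$$
\sL:=\big(N_F\boxtimes B^{\boxtimes b}\big)(-\mathscr D_1-\cdots-\mathscr D_b).
$$

\smallskip
\noindent\emph{Step 1. We have $H^q(C_n\times C^b,\sL)=0$ for $q<q(b)$.}

It suffices to show that $R^q\rho_*\sL=0$ for $q<q(b)$. Suppose not, and let $q<q(b)$ be the smallest integer with $R^q\rho_*\sL\neq 0$. Let $Z$ be an irreducible component of the support of this sheaf, and let $c$ be its codimension in $C^b$. We argue as in the acyclicity lemma of Peskine--Szpiro.

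Let $\sO$ be the local ring of $C^b$ at the generic point of $Z$, with residue field $\kappa$, and let $\mathscr K$ be the localization of $R\rho_*\sL$ at that point. The ring $\sO$ is regular of dimension $c$, so the self-duality of the Koszul resolution of $\kappa$ gives
$$
\mathscr K\otimes^{\mathbf L}_{\sO}\kappa\cong \mathbf{R}\!\Hom_{\sO}(\kappa,\mathscr K)[c].
$$
The lowest cohomology module $H^q(\mathscr K)$ is nonzero and has finite length. Therefore
$$
H^{q-c}\big(\mathscr K\otimes^{\mathbf L}_{\sO}\kappa\big)\cong\Hom_{\sO}\big(\kappa,H^q(\mathscr K)\big)\neq 0.
$$
The restriction of $\sL$ to the fiber of $\rho$ over $(x_1,\ldots,x_b)$ is $N_{F-x_1-\cdots-x_b}$. By base change and semicontinuity, we get
$$
H^{q-c}\big(C_n,N_{F-x_1-\cdots-x_b}\big)\neq 0\quad\text{for all }(x_1,\ldots,x_b)\in Z.
$$
By (\ref{eq:cohN}), this forces $Z\subseteq W_i$ for $i=n-q+c$. Here $i\geq 1$ because $q<n$. Lemma \ref{lem:dim} now gives
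$$
b-c=\dim Z\leq h^0(F)-(n-q+c).
$$
Thus $q\geq n+b-h^0(F)$, which is a contradiction.

\smallskip
\noindent\emph{Step 2. The theorem holds with $M_B$ in place of $M_U$.}

Since $B$ separates $n$ points, the line bundle $\pr_2^*B(-\mathscr D)$ on $C_n\times C$ has direct image $M_B$ and first higher direct image $H^1(C,B)\otimes\sO_{C_n}$. Both are locally free. By the K\"unneth formula over $C_n$, we have $\pi_*\sL=M_B^{\otimes b}\otimes N_F$, and $R^i\pi_*\sL$ is a direct sum of copies of $M_B^{\otimes(b-i)}\otimes N_F$ for $1\leq i\leq b$. It is zero for $i>b$. (Compare \cite[Lemma 2.4]{NP}.)

We use induction on $q$, for all $b$ at once. The assertion is trivial for $q<0$. Let $0\leq q<q(b)$, and consider the Leray spectral sequence
$$
E_2^{a,i}=H^a(C_n,R^i\pi_*\sL)\Longrightarrow H^{a+i}(C_n\times C^b,\sL).
$$
The differentials arriving at the position $(q,0)$ start from the positions $(q-i-1,i)$ with $1\leq i\leq b$. By (\ref{eq:qb}) we have $q-i-1<q(b-i)$, so these terms vanish by the induction hypothesis. Hence $H^q(C_n,M_B^{\otimes b}\otimes N_F)=E_2^{q,0}$ injects into $H^q(C_n\times C^b,\sL)$, which is zero by Step 1.

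\smallskip
\noindent\emph{Step 3. The general case.}

Put $Q:=H^0(C,B)/U$. Comparing the sequences (\ref{eq:MU}) for $U$ and for $H^0(C,B)$, we obtain an exact sequence
$$
0\longrightarrow M_U\longrightarrow M_B\longrightarrow Q\otimes\sO_{C_n}\longrightarrow 0.
$$
The $b$-th tensor power of the complex $[M_B\to Q\otimes\sO_{C_n}]$, placed in degrees $0$ and $1$, is thus a right resolution of $M_U^{\otimes b}$. Its term in degree $i$ is a direct sum of copies of $M_B^{\otimes(b-i)}$. So it is enough to have
$$
H^{q-i}\big(C_n,M_B^{\otimes(b-i)}\otimes N_F\big)=0\quad\text{for }0\leq i\leq b.
$$
For $q<q(b)$, this follows from (\ref{eq:qb}) and Step 2.
\end{proof}

\subsection{Weight-one syzygies of incomplete linear series}
When $U=H^0(C,B)$, the first part of the next statement is the theorem of Niu--Park \cite{NP}.

\begin{corollary}\label{weightone}
Let $B$ and $L$ be line bundles on $C$, and $p\geq 0$ be an integer. Let $U\subseteq H^0(C,B)$ be a subspace that separates $p+1$ points, and assume that
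$$
h^1(C,L-B)\leq\dim U-p-2.
$$
Consider the graded $\Sym H^0(C,L)$-module $\Gamma=U\oplus\bigoplus_{m\geq 1}H^0(C,B+mL)$, with $U$ in degree zero. Then one has the following:
\begin{enumerate}
\item $K_{i,1}(\Gamma;H^0(C,L))=0$ for $0\leq i\leq p$.
\item If $\deg L\geq 2g+p$, then $K_{i,q}(\Gamma;H^0(C,L))=0$ for $0\leq i\leq p$ and all $q\geq 1$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) We work on $C_n$ with $n=i+1$, and use Voisin's description of Koszul cycles (\cite{Vo}, \cite[Lemma 1.1]{EL15}). It states that $H^0(C_n,E_B\otimes N_L)$ is the kernel of the Koszul differential
$$
\wedge^{i}H^0(L)\otimes H^0(B+L)\longrightarrow\wedge^{i-1}H^0(L)\otimes H^0(B+2L),
$$
and that the evaluation map
$$
\wedge^{i+1}H^0(L)\otimes H^0(B)=H^0(C_n,N_L)\otimes H^0(B)\longrightarrow H^0(C_n,E_B\otimes N_L)
$$
is the preceding Koszul differential. Hence $K_{i,1}(\Gamma;H^0(L))$ is the cokernel of
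$$
H^0(C_n,N_L)\otimes U\longrightarrow H^0(C_n,E_B\otimes N_L).
$$
By (\ref{eq:MU}), this cokernel is a subspace of $H^1(C_n,M_U\otimes N_L)$.

Put $b:=\dim U-n-1$ and $F:=K_C+B-L$. The hypothesis gives $b\geq h^1(L-B)=h^0(F)$. The bundle $M_U$ has rank $b+1$ and determinant $N_B^{-1}$, so $M_U^*\cong\wedge^bM_U\otimes N_B$. By Serre duality,
$$
H^1(C_n,M_U\otimes N_L)^*\cong H^{n-1}\big(C_n,\wedge^bM_U\otimes N_F\big).
$$
As $\wedge^bM_U$ is a direct summand of $M_U^{\otimes b}$, the last group vanishes by Theorem \ref{vanishing}.

\smallskip
\noindent(2) Let $q\geq 2$, and put $B':=B+(q-1)L$. Then $K_{i,q}(\Gamma;H^0(L))$ is the group considered in (1) for the complete series $H^0(C,B')$. This series separates $p+1$ points, because $B$ does and $L$ is base point free. Since $\dim U\geq 2$, we have $\deg B>0$, and so $\deg(L-B')<0$. Riemann--Roch gives
$$
h^0(B')-h^1(L-B')\geq(\deg B'+1-g)-(\deg B'-\deg L+g-1)=\deg L-2g+2\geq p+2.
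$$
Thus (1) applies to $H^0(C,B')$.
\end{proof}

\section{Properties of double adjoint embeddings}\label{sec:main}

\noindent In this section, $X$ is a nonsingular projective surface, and we write $K=K_X$. We first prove a criterion for the vanishing of syzygies of a sum of two line bundles. Theorem \ref{main1} follows by applying it on $X$, and Theorem \ref{main2} by applying it on the blowups of $X$ at a point.

\subsection{Projective normality and property $N_p$}
For multiplication maps, the idea of splitting a line bundle into summands and restricting to a curve in each summand is used by Gallego--Purnaprajna \cite{GP}. In the next theorem, two summands control all the syzygies up to the $p$-th step.

\begin{theorem}\label{criterion}
Let $B$ and $G$ be line bundles on $X$, put $L=B+G$, and let $p\geq 0$ be an integer. Assume the following:
\begin{enumerate}
\item[(a)] $B$ separates $p+1$ points, and each of $|B|$ and $|G|$ contains a nonsingular connected curve.
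\item[(b)] $H^1(X,G)=0$, and $H^1(X,B+mL)=H^1(X,(m+1)L)=0$ for all $m\geq 0$.
\item[(c)] $(B-K)\cdot G\geq p+3$ and $(G-K)\cdot B\geq p+2$.
\item[(d)] $h^0(X,B)-h^0(X,K+B-G)\geq p+3$.
\end{enumerate}
Then $K_{i,q}(X,L)=0$ for $0\leq i\leq p$ and $q\geq 2$.
\end{theorem}

\begin{proof}
Let $C\in|B|$ and $D\in|G|$ be nonsingular connected curves, defined by sections $s$ and $t$. Put
$$
V:=H^0(X,L),\qquad \ell:=st\in V,\qquad \overline V:=V/\Bbbk\ell.
$$
Consider the graded $\Sym V$-modules
$$
R:=R(X,L)\quad\text{and}\quad R':=\bigoplus_{m\geq 0}H^0(X,B+mL).
$$
Multiplication by $\ell$ on $R$ is the composition of the injective maps
$$
R(-1)\stackrel{s}{\longrightarrow}R'(-1)\stackrel{t}{\longrightarrow}R.
$$
Since $D$ is connected and $H^1(X,B+mL)=0$ for $m\geq 0$, the cokernel of the second map is $R(D,L|_D)$. Since $H^1(X,mL)=0$ for $m\geq 1$, the cokernel of the first map is $\Gamma(-1)$, where
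$$
\Gamma=U\oplus\bigoplus_{m\geq 1}H^0\big(C,(B+mL)|_C\big)\quad\text{and}\quad U=H^0(X,B)/\Bbbk s\subseteq H^0(C,B|_C).
$$
We thus have an exact sequence of graded $\Sym\overline V$-modules
$$
0\longrightarrow\Gamma(-1)\longrightarrow R/\ell R\longrightarrow R(D,L|_D)\longrightarrow 0.
$$
By Lemma \ref{lem:koszul} (1), it induces exact sequences
\begin{equation}\label{eq:les}
K_{i,q-1}(\Gamma;\overline V)\longrightarrow K_{i,q}(X,L)\longrightarrow K_{i,q}\big(R(D,L|_D);\overline V\big).
\end{equation}
We show that the two outer terms vanish for $0\leq i\leq p$ and $q\geq 2$.

Consider first the curve $D$. As $H^1(X,B)=0$, the restriction map $\overline V\to H^0(D,L|_D)$ is surjective, and its kernel annihilates $R(D,L|_D)$. By adjunction and (c),
$$
\deg L|_D=2g(D)-2+(B-K)\cdot G\geq 2g(D)+1+p.
$$
Theorem \ref{green} and Lemma \ref{lem:koszul} (2) show that the right-hand term of (\ref{eq:les}) is zero.

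We turn to the curve $C$. As $H^1(X,G)=0$, the restriction map $\overline V\to H^0(C,L|_C)$ is surjective, and its kernel annihilates $\Gamma$. The subspace $U$ separates $p+1$ points by (a). The exact sequence
$$
0=H^1(X,G)\longrightarrow H^1(C,G|_C)\longrightarrow H^2(X,G-B),
$$
together with Serre duality and (d), gives
$$
h^1\big(C,(L-B)|_C\big)\leq h^0(X,K+B-G)\leq h^0(X,B)-p-3=\dim U-p-2.
$$
Finally, by adjunction and (c),
$$
\deg L|_C=2g(C)-2+(G-K)\cdot B\geq 2g(C)+p.
$$
Corollary \ref{weightone} (2) and Lemma \ref{lem:koszul} (2) show that the left-hand term of (\ref{eq:les}) is zero. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
After replacing $P$ by $P+(d-p-6)A$, we may assume that
$$
L=2K+(p+6)A+P.
$$
If $(X,A)=(\nP^2,\sO_{\nP^2}(1))$, then $L=\sO_{\nP^2}(e)$ with $e\geq p\geq 1$, and Theorem \ref{green} applies. Otherwise, put
$$
G:=K+3A,\qquad F:=pA+P,\qquad B:=G+F=K+(p+3)A+P,
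$$
so that $L=B+G$. The bundle $F$ is ample because $p\geq 1$. We check the hypotheses of Theorem \ref{criterion}.

By Lemma \ref{lem:adjoint}, the bundles $G$ and $B$ are ample and base point free, and $B$ separates $p+1$ points. So (a) follows from Bertini's theorem. Each line bundle in (b) is the sum of $K$ and an ample line bundle, so (b) follows from Kodaira vanishing. For (c), we have
$$
(B-K)\cdot G\geq(p+3)A\cdot G\geq p+3\quad\text{and}\quad (G-K)\cdot B=3A\cdot(G+F)\geq 3(p+1).
$$
For (d), formula (\ref{eq:RR}) with $a=3$ gives
$$
h^0(B)-h^0(K+B-G)=\tfrac32\,A\cdot G+3\,A\cdot F\geq\tfrac32+3p\geq p+3,
$$
where the last inequality uses $p\geq 1$. Thus the ample line bundle $L$ satisfies (\ref{eq:Np}), and hence $N_p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (1), write
$$
K+dA+P=2K+(d-t)A+\big(P+(tA-K)\big)
$$
and apply Theorem \ref{main1}. For (2), apply it with $A=K$ and $P=0$.
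\end{proof}

\begin{example}
Theorem \ref{criterion} can give the exact answer. Let $X$ be a del Pezzo surface of degree one, and put $A=-K$, $G=A$ and $B=(p+2)A=K+(p+3)A$. Condition (a) holds by Lemma \ref{lem:adjoint} and because a general member of $|A|$ is an elliptic curve. Condition (b) holds by Kodaira vanishing. The two intersection numbers in (c) are $p+3$ and $2p+4$, and the difference in (d) is $2p+3$. We recover the known fact that $(p+3)A$ satisfies $N_p$. On the other hand, $(p+2)A$ fails $N_p$, since it does not separate $p+2$ points on an elliptic curve in $|A|$.
\end{example}

\subsection{Singularities of the secant variety}
Suppose that a line bundle $L$ on $X$ separates $4$ points, and put $\Sigma=\Sigma_1(X,L)$. For a point $x\in X$, let $X_x\to X$ be the blowup at $x$, with exceptional curve $E$. We use the same letter for a line bundle on $X$ and for its pullback to $X_x$.

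We need the following facts from \cite{Ul} (see also \cite{CS}). The lines spanned by length two subschemes of $X$ form a $\nP^1$-bundle $\mathbf B$ over the Hilbert scheme $X^{[2]}$, and the natural map $\beta\colon\mathbf B\to\Sigma$ is an isomorphism over $\Sigma\setminus X$. The reduced preimage $Z$ of $X$ is a nonsingular divisor, isomorphic to the blowup of $X\times X$ along the diagonal. The fiber of $Z\to X$ over $x$ is $X_x$, and
\begin{equation}\label{eq:conormal}
\sO_{\mathbf B}(-Z)|_{X_x}\cong L-2E,\qquad N^*_{X_x/\mathbf B}\cong\sO_{X_x}^{\oplus 2}\oplus(L-2E).
\end{equation}

\begin{theorem}[Ullery {\cite[Theorem D]{Ul}}]\label{ullery}
Suppose that $L$ separates $4$ points, and that the natural map
$$
S^mH^0(X,L\otimes\mf m_x^2)\longrightarrow H^0(X,mL\otimes\mf m_x^{2m})
$$
is surjective for all $x\in X$ and $m\geq 1$. Then $\Sigma$ is normal.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main2}]
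We may assume that $d=9$. Since $K+3A$ is nef, the bundle
$$
L=K+6A+(K+3A+P)
$$
separates $4$ points by Lemma \ref{lem:adjoint}. Put
$$
G:=K+4A,\qquad F:=A+P,\qquad B:=G+F.
$$
Then $L=B+G$, and both $B$ and $G$ are very ample by Lemma \ref{lem:adjoint}. Fix $x\in X$. We apply Theorem \ref{criterion} with $p=0$ on $X_x$ to the line bundles
$$
B':=B-E\quad\text{and}\quad G':=G-E,
$$
whose sum is $L-2E$. The canonical bundle of $X_x$ is $K':=K+E$.

Both $B'$ and $G'$ are base point free. A general member of $|B|$ or $|G|$ through $x$ is nonsingular and connected, and its strict transform lies in $|B'|$ or $|G'|$. This gives (a).

Let $a,b\geq 0$ with $a+b\geq 1$. The bundle $aB+bG$ has no higher cohomology by Kodaira vanishing. It is a sum of $a+b$ very ample line bundles, so its sections surject onto $(aB+bG)\otimes\sO_X/\mf m_x^{a+b}$. Therefore
\begin{equation}\label{eq:blowup}
H^i(X_x,aB'+bG')=H^i\big(X,(aB+bG)\otimes\mf m_x^{a+b}\big)=0\quad\text{for }i>0.
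\end{equation}
This gives (b). For (c), we compute
$$
(B'-K')\cdot G'=(5A+P)\cdot G-2\geq 3\quad\text{and}\quad (G'-K')\cdot B'=4A\cdot B-2\geq 2.
$$
For (d), note that $h^0(X_x,B')=h^0(X,B)-1$ and $h^0(X_x,K'+B'-G')=h^0(X,K+F)$. By (\ref{eq:RR}) with $a=4$, the difference of these two numbers is
$$
2A\cdot G+4A\cdot F-1\geq 5.
$$
Theorem \ref{criterion} now shows that the ring
$$
R(X_x,L-2E)=\bigoplus_{m\geq 0}H^0(X,mL\otimes\mf m_x^{2m})
$$
is generated in degree one. By Theorem \ref{ullery}, $\Sigma$ is normal.

For the Du Bois property, we follow \cite{CS} and \cite[\S5.2]{ENP}. The varieties $\mathbf B$, $Z$ and $X$ are nonsingular. So by \cite[Corollary 6.28]{Ko}, it suffices to check that
$$
\beta_*\sO_{\mathbf B}(-Z)=I_{X|\Sigma}\quad\text{and}\quad R^i\beta_*\sO_{\mathbf B}(-Z)=0\ \text{ for }i>0.
$$
The first equality holds because $\Sigma$ is normal. The second is clear away from $X$. At a point $x\in X$, the theorem on formal functions reduces it to
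$$
H^i\big(X_x,\sO_{\mathbf B}(-Z)\otimes S^mN^*_{X_x/\mathbf B}\big)=0\quad\text{for $i>0$ and $m\geq 0$}.
$$
By (\ref{eq:conormal}), the bundle here is a direct sum of line bundles $j(L-2E)$ with $j\geq 1$. These have no higher cohomology by (\ref{eq:blowup}), and the proof is complete.
\end{proof}

\section{Open problems}\label{sec:problems}

\noindent We keep the notation of Theorem \ref{main1}. Our argument uses one copy of $K_X$ for each of the two curves in the hyperplane section, so it does not reach single adjoint bundles. The example of Caucci--Park \cite{CP} rules out Mukai's constant, but not a larger one.

\begin{problem}
Is there a constant $c$ such that $K_X+(p+c)A+P$ satisfies $N_p$ for all surfaces $X$ and all $A$, $P$ and $p$?
\end{problem}

For curves, the results of \cite{ENP} show that passing from the curve to its $k$-th secant variety costs $2k$ in the degree. The step from $d\geq 7$ in Theorem \ref{main1} to $d\geq 9$ in Theorem \ref{main2} follows the same pattern.

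\begin{problem}
Is there a constant $c$ such that, for $d\geq 2k+p+c$, the $k$-th secant variety of $X$ embedded by $2K_X+dA+P$ is normal, projectively normal, and satisfies the property $N_{k+2,p}$?
\end{problem}

In higher dimension, the two components of a reducible hyperplane section are no longer curves. The same method would then need the following.

\begin{problem}
Find an analogue of Corollary \ref{weightone} for varieties of dimension at least two.
\end{problem}

\end{document}
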